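\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Mass-critical scattering on Damek-Ricci spaces]
{The mass-critical Schr\"odinger equation\\ on hyperbolic and Damek-Ricci spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}

\begin{document}

\begin{abstract}
We prove that the defocusing mass-critical Schr\"odinger equation is globally well posed and scatters for all $L^2$ data on every Damek-Ricci space, and in particular on the real hyperbolic spaces $\mathbb H^n$, $n\ge2$. No smallness or symmetry is assumed. This extends the theorem of Wilson and Yu for radial data on $\mathbb H^3$. The complex-time kernel estimates and the convolution inequality of Anker, Pierfelice and Vallarino are used to show that a minimal counterexample has finite energy. We also prove an inverse Strichartz theorem on these spaces, and large data bounds for the equations which describe concentration along a geodesic.
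\end{abstract}

\maketitle

\section{Introduction}

A central question about a nonlinear dispersive equation is whether large solutions of critical regularity behave for long times like linear ones. We begin with the Euclidean case. Let $n\ge2$ and $p=2+\frac4n$, and consider the defocusing Cauchy problem
\begin{equation}\label{NLS}
\begin{cases}
\;i\,\partial_tu+\Delta u=F(u),\qquad F(u)=|u|^{4/n}u,\\
\;u(0)=f\in L^2 .
\end{cases}
\end{equation}
On $\R^n$, dilations and Galilean transformations preserve the equation, the \emph{mass} $\|u(t)\|_2^2$ and the space-time $L^p$ norm. For small $f$, the Strichartz estimates give a global solution in $L^p(\R\times\R^n)$, and such a solution \emph{scatters}: $e^{-it\Delta}u(t)$ converges in $L^2$ as $t\to\pm\infty$. Dodson \cite{D1,D2} proved that the solution is global and belongs to $L^p(\R\times\R^n)$ for every $f\in L^2(\R^n)$.

On real hyperbolic spaces, Anker and Pierfelice \cite{AP} proved scattering for \eqref{NLS} with small $L^2$ data. Large data in $H^1$ were treated by Banica, Carles and Staffilani \cite{BCS} in the radial case and by Ionescu and Staffilani \cite{IS} in general. Below the energy space, Staffilani and Yu \cite{SY} reached radial data in $H^s(\mathbb H^2)$ with $s>3/4$, and Wilson and Yu \cite{WY} reached radial data in $L^2(\mathbb H^3)$. The energy-critical problem on $\mathbb H^3$ was solved without symmetry by Ionescu, Pausader and Staffilani \cite{IPS}. To our knowledge, the mass-critical problem for general $L^2$ data has remained open in every dimension.

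We solve it on every \emph{Damek-Ricci space} $S$. These solvable Lie groups include all noncompact symmetric spaces of rank one. We show in Theorem \ref{main} that, for each $f\in L^2(S)$, the solution of \eqref{NLS} is global and satisfies
\begin{equation}\label{bound}
\|u\|_{L^p(\R\times S)}\le C\big(\|f\|_{L^2(S)}\big).
\end{equation}

Our starting point is the linear theory of Anker, Pierfelice and Vallarino \cite{APV}. They invert the Abel transform to estimate the heat kernel in complex time, and they replace the Kunze-Stein phenomenon by a convolution inequality for radial kernels. That inequality tolerates polynomial factors in the distance. Since differentiating the kernel only produces such factors, derivatives of the propagator cost nothing away from $t=0$. In Section \ref{kernels} we obtain in this way a regularized form of the estimate
\[
\|L\,e^{itL}\|_{L^{p'}(S)\to L^p(S)}\le C_\eta\,|t|^{-5/2}\qquad\forall\,|t|\ge\eta>0,
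\]
where $L$ is the Laplacian shifted to the edge of its spectrum. This decay can be integrated twice. The double Duhamel argument of \cite{CKSTT} then shows that a solution which stays compact in $L^2$ modulo translations is bounded in $H^1$. The Morawetz weight of \cite{IS} rules out such a solution.

To produce a compact solution from a failure of \eqref{bound}, we follow the scheme of \cite{B2,KM,TVZ}, with the Euclidean theorem as an input as in \cite{IPS}. Two difficulties are specific to nonradial $L^2$ data. First, a wave packet of width $\eps$ and frequency about $\eps^{-2}$ travels a distance of order one before it disperses, so it feels the curvature. Its profile solves the \emph{beam equation}
\begin{equation}\label{beam}
i\,\partial_tw+\Delta w-\tfrac{\kappa^2}4\,\langle R(\kappa t)x,x\rangle\,w=F(w),\qquad x\in\R^n,
\end{equation}
where $R$ is the curvature operator along a geodesic. On $\mathbb H^n$ one has $R=-\operatorname{diag}(1,\dots,1,0)$. We derive this equation in Section \ref{geodesics} and prove the analogue of \eqref{bound} for it in Theorem \ref{beamthm}.

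Secondly, one needs an inverse Strichartz theorem. The Euclidean ones \cite{B1,BV}, and their extension to potentials \cite{J}, rest on bilinear restriction estimates. In Section \ref{inverse} we first locate a time scale, as Jao, Killip and Visan do \cite{JKV}. We then work directly with the kernel, using nonstationary phase and Ramsey's theorem.

As an application of \eqref{bound}, in Section \ref{application} we obtain scattering in $H^s(S)$ for $0\le s\le1$, and asymptotic completeness in $L^2(S)$. Our argument is by compactness and gives no explicit constant in \eqref{bound}.

\section{Damek-Ricci spaces}

We collect here the facts that we use, and refer to \cite{ADY,APV} for details.

Let $N$ be a group of Heisenberg type with Lie algebra $\mathfrak v\oplus\mathfrak z$. Put $m_1=\dim\mathfrak v$, which is even, and $m_2=\dim\mathfrak z\ge1$. The space $S$ is the extension of $N$ by its dilations, with the standard left invariant metric. We allow $m_1=0$, which gives the real hyperbolic spaces. Set $n=m_1+m_2+1$ and $Q=m_1/2+m_2$. We write $e$ for the identity and $d$ for the distance, and we always use the Riemannian measure.

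The manifold $S$ is simply connected and has nonpositive curvature, so $d^2$ is smooth. It is harmonic: the Jacobian of the exponential map at any vector of length $r$ is
\[
J(r)=\Big(\frac{\sinh(r/2)}{r/2}\Big)^{m_1}\Big(\frac{\sinh r}r\Big)^{m_2}.
\]
Put $A(r)=r^{n-1}J(r)$. The function $A'/A$ decreases to $Q$.

The operator $L=\Delta+Q^2/4$ has spectrum $(-\infty,0]$. Replacing $\Delta$ by $L$ in \eqref{NLS} multiplies solutions by $e^{iQ^2t/4}$, and we do so from now on. For $\tau\ne0$ with $\Rea\tau\ge0$, let $h_\tau$ be the radial kernel of $e^{\tau L}$. With $l=\lceil m_2/2\rceil$, put
\[
H_\tau(s)=\Big(-\frac1{\sinh s}\,\partial_s\Big)^{l}\Big(-\frac1{\sinh(s/2)}\,\partial_s\Big)^{m_1/2}e^{-s^2/4\tau}.
\]
The inversion formula for the Abel transform gives
\begin{equation}\label{abel}
h_\tau(r)=\begin{cases}
c_S\,\tau^{-1/2}H_\tau(r)&\text{if $m_2$ is even},\\[1mm]
c_S\,\tau^{-1/2}\displaystyle\int_r^\infty H_\tau(s)\,d\nu(s)&\text{if $m_2$ is odd},
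\end{cases}
\end{equation}
where $d\nu(s)=(\cosh s-\cosh r)^{-1/2}\sinh s\,ds$.

We shall use three results of \cite{APV}. By \cite[Proposition 3.1]{APV}, the kernel $h_{it}$ is uniformly bounded for $|t|\ge1$, and
\begin{equation}\label{pointwise}
|h_{it}(r)|\lesssim|t|^{-n/2}(1+r)^{\frac{n-1}2}e^{-\frac Q2r}\qquad\forall\,0<|t|\le1 .
\end{equation}
By \cite[Theorem 4.2]{APV}, for $2<q<\infty$ and every radial kernel $K$,
\begin{equation}\label{KS}
\|f*K\|_q\le C_q\Big(\int_0^\infty|K(r)|^{q/2}\phi_0(r)A(r)\,dr\Big)^{2/q}\|f\|_{q'},
\end{equation}
where $\phi_0(r)\lesssim(1+r)e^{-Qr/2}$ is the basic spherical function. By \cite[Theorem 4.3]{APV}, for the same $q$,
\begin{equation}\label{disp}
\|e^{itL}\|_{q'\to q}\lesssim\begin{cases}|t|^{-n(\frac12-\frac1q)}&\text{if }0<|t|\le1,\\ |t|^{-3/2}&\text{if }|t|>1.\end{cases}
\end{equation}
Note that $n(\frac12-\frac1p)=\frac2p$. Finally, put $\langle D\rangle=(1-\Delta)^{1/2}$. Since the Ricci curvature is bounded below, Bakry's theorem \cite{Ba} gives
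\begin{equation}\label{riesz}
\|\langle D\rangle f\|_q\asymp\|f\|_q+\|\nabla f\|_q\qquad\forall\,1<q<\infty .
\end{equation}
We write $\|\cdot\|_q$ for norms in space, and $\|\cdot\|_{q,I}$ for the space-time $L^q$ norm over a time interval $I$.

\section{Kernel estimates in complex time}\label{kernels}

We need two further consequences of \eqref{abel}: a bound for the time derivative of the kernel, and its leading term for small times.

\begin{prop}\label{kernelprop}
Let $\tau\ne0$ with $\Rea\tau\ge0$.
\begin{itemize}
\item[(i)] If $|\tau|\ge\eta>0$, then
\[
|\partial_\tau h_\tau(r)|\le C_\eta\,|\tau|^{-5/2}(1+r)^{n+2}e^{-\frac Q2r}.
\]
\item[(ii)] If $|\tau|\le1$, then, uniformly for $r$ in bounded sets,
\[
h_\tau(r)=(4\pi\tau)^{-n/2}e^{-r^2/4\tau}\big(J(r)^{-1/2}+O(|\tau|^{1/2})\big).
\]
\end{itemize}
\end{prop}

\begin{proof}
Put $m=l+m_1/2=\lfloor n/2\rfloor$. Induction on the number of derivatives gives
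\[
H_\tau(s)=e^{-s^2/4\tau}\sum_{j=1}^m\tau^{-j}c_j(s),
\]
where the $c_j$ are smooth and even, they are $O((1+s)^me^{-(l+m_1/4)s})$ together with their derivatives, and
\[
c_m(s)=\Big(\frac s{2\sinh s}\Big)^l\Big(\frac s{2\sinh(s/2)}\Big)^{m_1/2}.
\]
For $j\ge1$ and $|\tau|\ge\eta$ we have
\[
\big|\partial_\tau\big(\tau^{-j-1/2}e^{-s^2/4\tau}\big)\big|\le C_\eta|\tau|^{-5/2}(1+s)^2 .
\]
If $m_2$ is even, then $l+m_1/4=Q/2$ and (i) follows. If $m_2$ is odd, then $l+m_1/4=(Q+1)/2$, and (i) follows from
\[
\int_r^\infty(1+s)^{m+2}e^{-\frac{Q+1}2s}\,d\nu(s)\lesssim(1+r)^{m+2}e^{-\frac Q2r},
\]
which is seen by taking $\cosh s/\cosh r$ as the variable.

We first prove (ii) up to a constant factor. If $m_2$ is even, it is enough to note that $c_m$ is proportional to $J^{-1/2}$. If $m_2$ is odd, we substitute $s^2=r^2+v$. Then $c_j(s)\,d\nu(s)=v^{-1/2}B_j(v)\,dv$, where $B_j$ is smooth on $[0,\infty)$ and rapidly decreasing with its derivative, uniformly for bounded $r$. Moreover $B_m(0)=c_m(r)(\sinh r/2r)^{1/2}$ is proportional to $J(r)^{-1/2}$. The function $v^{-1/2}(B_j(v)-B_j(0)e^{-v})$ vanishes at $0$ and has an integrable derivative. One integration by parts therefore gives
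\[
\int_0^\infty v^{-1/2}B_j(v)\,e^{-v/4\tau}\,dv=B_j(0)\sqrt{4\pi\tau}+O(|\tau|),
\]
and the expansion follows. In both cases the constant is fixed by the relation $h_\tau(0)\sim(4\pi\tau)^{-n/2}$ as $\tau\downarrow0$.
\end{proof}

For $0<\delta\le1$ put $P_\delta=\delta^{-1}(1-e^{\delta L})$. These bounded nonnegative operators increase to $-L$ as $\delta\downarrow0$.

\begin{corollary}\label{smoothing}
For every $\eta>0$ there is a constant $C_\eta$, independent of $\delta$, such that
\[
\|P_\delta\,e^{itL}\|_{p'\to p}\le C_\eta\,|t|^{-5/2}\qquad\forall\,|t|\ge\eta .
\]
\end{corollary}

\begin{proof}
The kernel is the mean of $-\partial_\tau h_\tau$ over the segment $[it,it+\delta]$. We insert Proposition \ref{kernelprop}(i) into \eqref{KS}. The integrand is a polynomial times $e^{-Q(p-2)r/4}$, so the integral converges.
\end{proof}

\section{Schr\"odinger equations along geodesics}\label{geodesics}

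In this section we place the equation on $S$, the beam equations and the Euclidean equation in one continuous family.

Let $\mathcal O$ be the compact set of orthonormal frames $b=(b_1,\dots,b_n)$ at $e$. Let $\gamma_b$ be the geodesic with initial velocity $b_n$, let $b(s)$ be the parallel transport of $b$ along it, and put
\[
R_b(s)_{ij}=\langle R(b_i(s),\dot\gamma_b)\dot\gamma_b,b_j(s)\rangle .
\]
The last row and the last column of $R_b$ vanish. By homogeneity, each translate $R_b(s_0+\cdot)$ equals $R_{b'}$ for some $b'\in\mathcal O$.

\begin{definition}
Let $\omega=(b,\kappa,\eps)\in\mathcal O\times[0,\infty)\times[0,1]$. If $\eps=0$, we denote by $U_\omega(t,t')$ the unitary propagator of the linear part of \eqref{beam} with $R=R_b$. If $\eps>0$, we set
\[
\Pi(t,x)=\exp_{\gamma_b(\kappa t)}\Big(\eps\sum_jx_jb_j(\kappa t)\Big),\qquad
\theta(t,x)=\frac{\kappa^2t}{4\eps^2}+\frac{\kappa x_n}{2\eps},
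\]
we define unitary maps $\Gamma_\omega(t):L^2(S)\to L^2(\R^n)$ by
\[
\Gamma_\omega(t)f(x)=\eps^{n/2}J(\eps|x|)^{1/2}e^{-i\theta(t,x)}f(\Pi(t,x)),
\]
and we put $U_\omega(t,t')=\Gamma_\omega(t)\,e^{i\eps^2(t-t')L}\,\Gamma_\omega(t')^{-1}$. In both cases $K_\omega(t,x;t',x')$ denotes the kernel of $U_\omega(t,t')$, and $U_\omega(t)=U_\omega(t,0)$.
\end{definition}

Suppose that $\eps=0$. We recall some standard properties of quadratic Hamiltonians; see \cite[Chapter 3]{CR}. The classical trajectories solve the Jacobi equation $\ddot Y+\kappa^2R_b(\kappa t)Y=0$, which has no conjugate points. For $t\ne t'$, the trajectory with $Y(t')=x'$ and $Y(t)=x$ has action
\[
\mathcal S(t,x;t',x')=\frac14\int_{t'}^t\big(|\dot Y|^2-\kappa^2\langle R_b(\kappa s)Y,Y\rangle\big)\,ds,
\]
a quadratic form in $(x,x')$. The matrix solution with value $0$ and derivative $I$ at time $t'$ has determinant $(t-t')^nJ(\kappa|t-t'|)$. Hence the Van Vleck formula reads
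\begin{equation}\label{mehler}
K_\omega=(4\pi i(t-t'))^{-n/2}\,J(\kappa|t-t'|)^{-1/2}\,e^{i\mathcal S}.
\end{equation}
By interpolation, for some $c>0$,
\begin{equation}\label{beamdisp}
\|U_\omega(t,t')\|_{p'\to p}\lesssim|t-t'|^{-2/p}e^{-c\kappa|t-t'|}.
\end{equation}
Each trajectory $Y$ gives a \emph{Galilean symmetry} of \eqref{beam} and of its linear part,
\begin{equation}\label{galilei}
w(t,x)\mapsto e^{i(\dot Y(t)\cdot x/2+\vartheta(t))}\,w(t,x-Y(t)),
\end{equation}
with a suitable real function $\vartheta$. Here $\dot Y_n$ is constant. The dilation $w\mapsto\ell^{n/4}w(\ell t,\sqrt\ell\,x)$ changes $\kappa$ into $\kappa\ell$, and preserves the mass and the space-time $L^p$ norm.

\begin{prop}\label{continuity}
The kernel $K_\omega(t,x;t',x')$ is jointly continuous in all its variables, including $\omega$, on the set $t\ne t'$. The operator $U_\omega(t,t')$ is strongly continuous in $(\omega,t,t')$.
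\end{prop}

\begin{proof}
Only the limit $\eps\to0$ of the kernel needs an argument. The first and second variation formulas for the energy of a geodesic give, locally uniformly,
\[
\frac{d(\Pi(t,x),\Pi(t',x'))^2}{t-t'}=\kappa^2(t-t')+2\eps\kappa(x_n-x_n')+4\eps^2\mathcal S+O(\eps^3).
\]
After division by $4\eps^2$, the first two terms equal $\theta(t,x)-\theta(t',x')$. Proposition \ref{kernelprop}(ii) now shows that $K_\omega$ tends to \eqref{mehler}.

It follows that $U_\omega(t,t')$ is weakly continuous for $t\ne t'$, and hence strongly continuous, since it is unitary. Near $t=t'$ we factor it through a third time.
\end{proof}

Put $a_\omega(x)=J(\eps|x|)^{1/p-1/2}\le1$. For $t_0\in[-\infty,\infty]$ define
\[
T_\omega f(t)=a_\omega U_\omega(t)f,\qquad
D_{\omega,t_0}G(t)=\int_{t_0}^ta_\omega U_\omega(t,s)\,a_\omega G(s)\,ds .
\]
A change of variables in \eqref{disp}, together with \eqref{beamdisp}, gives
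\begin{equation}\label{unifdisp}
\|a_\omega U_\omega(t,s)a_\omega\|_{p'\to p}\le C|t-s|^{-2/p},
\end{equation}
with $C$ independent of $\omega$. By the Hardy-Littlewood-Sobolev inequality and the $TT^*$ argument, the operators $T_\omega:L^2(\R^n)\to L^p(\R^{1+n})$ and $D_{\omega,t_0}:L^{p'}(\R^{1+n})\to L^p(\R^{1+n})$ are uniformly bounded.

The \emph{solution with data} $(\omega,t_0,f)$ is the solution of
\begin{equation}\label{integral}
v=T_\omega f-iD_{\omega,t_0}F(v).
\end{equation}
It has the form $v=a_\omega w$, where
\[
w(t)=U_\omega(t)\Big(f-i\int_{t_0}^tU_\omega(s)^*a_\omega F(v(s))\,ds\Big)
\]
is continuous in $L^2$ and has constant mass $\|f\|_2^2$. If $\eps=0$, then \eqref{integral} is the Duhamel form of \eqref{beam}. If $\eps>0$, it is the Duhamel form of \eqref{NLS} on $S$, written for $w(t)=\Gamma_\omega(t)u(\eps^2t)$. In that case $u$ and $v$ have the same space-time $L^p$ norm.

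\begin{lemma}\label{stability}
For every $B>0$ there are $\delta_B,C_B>0$, independent of $\omega$, with the following property. Let $I$ be an interval whose closure in $[-\infty,\infty]$ contains $t_0$. Suppose that $\|\tilde v\|_{p,I}\le B$, and that $\mathcal E=\tilde v-T_\omega f+iD_{\omega,t_0}F(\tilde v)$ satisfies $\|\mathcal E\|_{p,I}\le\delta_B$. Then \eqref{integral} has a unique solution in $L^p(I\times\R^n)$, and $\|v-\tilde v\|_{p,I}\le C_B\|\mathcal E\|_{p,I}$.
\end{lemma}

\begin{proof}
On each side of $t_0$, cut $I$ into $O(1+B^p)$ consecutive intervals $I_j$ on which the norm of $\tilde v$ is below a small fixed constant. We use
\begin{equation}\label{lip}
|F(z)-F(z')|\lesssim(|z|+|z'|)^{p-2}|z-z'| .
\end{equation}
The equation $r=-\mathcal E-iD_{\omega,t_0}(F(\tilde v+r)-F(\tilde v))$ is solved by contraction on $I_1,I_2,\dots$ in turn, with $\|r\|_{p,I_j}\le2\|\mathcal E\|_{p,I}+C\sum_{i<j}\|r\|_{p,I_i}$. Uniqueness follows from \eqref{lip} on intervals where both solutions are small.
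\end{proof}

The choice $\tilde v=0$ gives local existence, and existence on $I$ whenever $\|T_\omega f\|_{p,I}$ is small. A maximal solution whose $L^p$ norm is finite in one time direction is global in that direction, because $w(t)$ would otherwise have a limit at the endpoint.

\begin{lemma}\label{limits}
Let $\omega_k\to\omega$, and let $t_k\to t_0$ in $[-\infty,\infty]$. Write $T_k=T_{\omega_k}$ and $D_k=D_{\omega_k,t_k}$.
\begin{itemize}
\item[(i)] The operators $T_k$ and $D_k$ converge strongly to $T_\omega$ and $D_{\omega,t_0}$, and so do their adjoints.
\item[(ii)] If $f_k$ is bounded in $L^2$ and $G_k$ is bounded in $L^{p'}$, then $T_kf_k+D_kG_k$ is precompact in $L^1_{\rm loc}(\R^{1+n})$.
\end{itemize}
\end{lemma}

\begin{proof}
We abbreviate $U_k=U_{\omega_k}$ and $a_k=a_{\omega_k}$.

(i) Fix $s\in\R$ and $g\in C_c(\R^n)$, and put $w_k(t)=U_k(t,s)g$. For fixed $t\ne s$, these functions converge pointwise and in $L^2$ by Proposition \ref{continuity}. By \eqref{pointwise} and \eqref{mehler}, $J(\eps_k|x|)^{-1/2}w_k(t)$ is uniformly bounded, so $|a_kw_k(t)|^p\le C|w_k(t)|^2$. Thus $a_kw_k(t)$ converges in $L^p(\R^n)$. By \eqref{unifdisp} and dominated convergence, $a_kw_k$ converges in $L^p(\{|t-s|\ge1\}\times\R^n)$. By uniform boundedness, this remains true when $g$ is replaced by the convergent sequence $U_k(s)f$. Taking $s=0$ and $s=2$, we get $T_kf\to T_\omega f$.

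For $G\in C_c(\R^{1+n})$, the vectors $U_k(s)^*a_kG(s)$ converge boundedly in $L^2$, so their integrals $T_k^*G$ converge. Both $D_kG$ and $D_k^*G$ have the form
\[
\int\sigma_k(\cdot,s)\,T_k\big[U_k(s)^*a_kG(s)\big]\,ds,
\]
where $\sigma_k(t,s)\in\{0,\pm1\}$ converges almost everywhere. They converge in $L^p$ by dominated convergence, and density gives (i).

(ii) Let $\chi\in C_c(\R^{1+n})$ and regard $A_k=\chi T_k$ as an operator into $L^2(\R^{1+n})$. The part of $A_kA_k^*$ with $|t-t'|\le\eta$ has norm $O(\eta)$, and the kernel of the remaining part converges uniformly. Hence $A_kA_k^*$ converges in norm to a compact operator. By the polar decomposition, $A_kf_k$ is precompact.

Next cut a bounded time interval into pieces $I_j$ of length $\eta$. On $I_j$ we have $D_kG_k=T_kf_{k,j}+r_k$, where $f_{k,j}$ is bounded in $L^2$ and $\|r_k(t)\|_2\lesssim\|G_k\|_{p',I_j}$. By H\"older's inequality, the $L^1_tL^2_x$ norm of $r_k$ is $O(\eta^{1-1/p})$. Since $\eta$ is arbitrary, (ii) follows.
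\end{proof}

Lemmas \ref{stability} and \ref{limits}(i) show that $v\in L^p(I\times\R^n)$ and $w(t)\in L^2$ depend continuously on $(\omega,f)$, on any interval $I$ where $\|v\|_{p,I}$ is finite. They also allow us to split off a weak limit.

\begin{prop}\label{split}
Let $\omega_k\to\omega$, $t_k\to t_0$ in $[-\infty,\infty]$, and $f_k\rightharpoonup\phi$ in $L^2$. Suppose that the solution $v$ with data $(\omega,t_0,\phi)$ and the solutions $r_k$ with data $(\omega_k,t_k,f_k-\phi)$ are global and bounded in $L^p(\R^{1+n})$. Then, for large $k$, the solutions with data $(\omega_k,t_k,f_k)$ are global and bounded in $L^p(\R^{1+n})$.
\end{prop}

\begin{proof}
By Lemma \ref{limits}(ii), every subsequence of $r_k$ has a further subsequence which converges almost everywhere and weakly in $L^p$ to some $r$. Then $F(r_k)\rightharpoonup F(r)$ in $L^{p'}$. Lemma \ref{limits}(i) gives $r=-iD_{\omega,t_0}F(r)$, and so $r=0$ by uniqueness. Thus $r_k\to0$ locally in measure, and so does $N_k=F(v+r_k)-F(v)-F(r_k)$. For each $\eta>0$,
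\[
|N_k|\le\eta|r_k|^{p-1}+C_\eta|v|^{p-1}.
\]
Dominated convergence applied to $(|N_k|-\eta|r_k|^{p-1})_+$ shows that $N_k\to0$ in $L^{p'}$. By Lemma \ref{limits}(i), we may now apply Lemma \ref{stability} to $\tilde v=v+r_k$.
\end{proof}

\section{Inverse Strichartz estimates}\label{inverse}

Our aim is to show that a linear solution with large $L^p$ norm has a nonzero weak limit in suitable coordinates. The main step is the following lemma on oscillatory integrals.

\begin{lemma}\label{concentration}
Let $Z\subset\R^{n+1}$ and $Y\subset\R^n$ be compact, and let $\alpha$ be continuous on $Z\times Y$. Let $\varphi_k$ be real functions which converge to $\varphi$ in $C^\infty$ near $Z\times Y$. Assume that, at every point of $Z\times Y$, the map $y\mapsto\nabla_z\varphi(z,y)$ is an immersion with definite second fundamental form.

Let $\lambda_k\ge1$, and write $|\cdot|_k$ for $\lambda_k^{n/2}$ times Lebesgue measure. Suppose that $E_k\subset Z$, $Y_k\subset Y$ and $g_k$ satisfy $|E_k|_k\le C$, $|Y_k|_k\ge c>0$, $|g_k|\le C\mathbf 1_{E_k}$, and
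\begin{equation}\label{large}
\lambda_k^{n/2}\Big|\int e^{i\lambda_k\varphi_k(z,y)}\alpha(z,y)\,g_k(z)\,dz\Big|\ge c\qquad\forall y\in Y_k .
\end{equation}
Then $\sup_y|Y_k\cap B(y,\lambda_k^{-1/2})|_k$ does not tend to zero.
\end{lemma}

\begin{proof}
Suppose that it does. The same then holds for balls of radius $M\lambda_k^{-1/2}$, for every fixed $M$. We pass to subsequences freely, and we drop the index from $\lambda_k$.

\emph{Step 1: localization.} Cut $Y$ into finitely many pieces on which $\alpha$ oscillates little in $y$, and keep a piece containing a fixed proportion of $Y_k$. Freezing $y$ in $\alpha$ changes the left side of \eqref{large} by at most $c/2$, so we may absorb $\alpha$ into $g_k$. Now cut $Z$ and $Y$ further and use the pigeonhole principle. After decreasing $c$, we may assume that
\[
\alpha=1,\qquad E_k\subset B(z_0,\varrho),\qquad Y_k\subset B(y_0,\varrho),\qquad|Y_k|_k=c,
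\]
where $(z_0,y_0)\in Z\times Y$, and $\varrho$ is a small number fixed in the next step in terms of $\varphi$ only.

\emph{Step 2: a Bessel inequality.} Let $\chi\in C_c^\infty(B(z_0,2\varrho))$ be real and equal to $1$ on $B(z_0,\varrho)$. Write $\varphi_y=\varphi_k(\cdot,y)$ and $e_{y,w}=\chi e^{i\lambda(\varphi_w-\varphi_y)}$. Given $y,w,y',w'\in Y_k$, put
\[
\xi=w-y,\qquad\xi'=y'-y,\qquad\zeta=w'-(y+\xi+\xi'),\qquad\mu=|\zeta|+|\xi||\xi'| .
\]
The phase in $\langle e_{y,w},e_{y',w'}\rangle$ is $-\lambda\Psi$, where
\[
\Psi=(\varphi_{w'}-\varphi_{y+\xi+\xi'})+(\varphi_{y+\xi+\xi'}-\varphi_{y+\xi}-\varphi_{y+\xi'}+\varphi_y).
\]
All $z$-derivatives of $\Psi$ are $O(\mu)$. With $G=\nabla_z\varphi(z_0,\cdot)$, we have
\[
\nabla_z\Psi=G'(y_0)\zeta+G''(y_0)(\xi,\xi')+\big(O(\varrho)+o(1)\big)\mu .
\]
Cover $\R^n$ by finitely many double cones $\mathcal C_1,\dots,\mathcal C_N$ with vertex $0$. If they are narrow enough and $\xi,\xi'$ lie in the same cone, definiteness shows that the normal component of $G''(y_0)(\xi,\xi')$ has size $\gtrsim|\xi||\xi'|$. The vector $G'(y_0)\zeta$ is tangential and has size $\asymp|\zeta|$. Hence $|\nabla_z\Psi|\gtrsim\mu$ for small $\varrho$ and large $k$, and integration by parts gives
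\[
|\langle e_{y,w},e_{y',w'}\rangle|\lesssim\big(1+\lambda|\zeta|+\lambda|\xi||\xi'|\big)^{-n-1}.
\]
The integral of the right side in $w'$ is $\lesssim\lambda^{-n}(1+\lambda|\xi||\xi'|)^{-1}$.

Suppose now that $y_1,\dots,y_M\in Y_k$ have mutual distances at least $M\lambda^{-1/2}$, and that all their differences lie in one cone $\mathcal C_l$. Let $W_j$ be a subset of $Y_k\cap(y_j+\mathcal C_l)$ which avoids $B(y_j,\lambda^{-1/2})$. For $w\in W_j$ we get
\[
\sum_{i=1}^M\int_{W_i}|\langle e_{y_j,w},e_{y_i,w'}\rangle|\,dw'\lesssim\lambda^{-n}\Big(1+\frac{M-1}{M+1}\Big)\lesssim\lambda^{-n}.
\]
Put $H(y,w)=\lambda^{n/2}\int_{E_k}e^{i\lambda(\varphi_w-\varphi_y)}dz$. Schur's test gives a Bessel inequality for the family $e_{y_j,w}$. Applied to $\mathbf 1_{E_k}$, it reads
\begin{equation}\label{bessel}
\sum_{j=1}^M\lambda^{n/2}\int_{W_j}|H(y_j,w)|^2\,dw\le C_1,
\end{equation}
with $C_1$ independent of $M$ and $k$.

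\emph{Step 3: choice of the points.} The function $H$ is the Gram kernel of the vectors $e^{i\lambda\varphi_y}\mathbf 1_{E_k}$ in $L^2(\lambda^{n/2}dz)$. Add $M_0$ of these vectors with suitable unimodular coefficients. By \eqref{large} and the Cauchy-Schwarz inequality,
\[
c^2M_0^2\lesssim M_0+M_0^2\max_{i\ne j}|H(y_i,y_j)| .
\]
So there are $M_0$ and $c_0>0$ such that any $M_0$ points of $Y_k$ include two with $|H|\ge c_0$.

Give the pair $\{y,w\}$ the colour $0$ if $|H(y,w)|<c_0$. Otherwise give it the least colour $l$ such that $w-y\in\mathcal C_l$. Let $\nu_k$ be normalized Lebesgue measure on $Y_k$. For $1\le l\le N$, let $\deg_l(y)$ be the $\nu_k$-measure of the set of $w$ for which $\{y,w\}$ has colour $l$. We may assume that the distribution of $(\deg_l)_l$ under $\nu_k$ converges weakly on $[0,1]^N$. There are $\mathcal J\subset\{1,\dots,N\}$ and $\eta,\vartheta>0$ such that the limit gives mass more than $\vartheta$ to the set where the coordinates in $\mathcal J$ exceed $\eta$ and the others vanish. Hence, for each $\delta>0$ and all large $k$, the set
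\[
Y_k'=\{y:\ \deg_l(y)>\eta\text{ for }l\in\mathcal J,\quad\deg_l(y)<\delta\text{ for }l\notin\mathcal J\}
\]
has measure greater than $\vartheta$.

Fix $M\ge M_0$. By Ramsey's theorem there is $M'$ such that every colouring of the pairs of $M'$ points with $N+1$ colours has a monochromatic set of $M$ points. Choose $M'$ independent uniform points of $Y_k'$. The probability that some pair has a colour outside $\mathcal J\cup\{0\}$, or has distance less than $M\lambda^{-1/2}$, is at most $M'^2(N\delta+o(1))/\vartheta$. This is less than $1$ for small $\delta$ and large $k$.

We thus obtain points $y_1,\dots,y_M\in Y_k'$, separated as in Step 2, all of whose pairs have the same colour $l$. Since $M\ge M_0$, we have $l\ne0$, and so $l\in\mathcal J$. Let $W_j$ consist of the $w\notin B(y_j,\lambda^{-1/2})$ for which $\{y_j,w\}$ has colour $l$. Then $\nu_k(W_j)\ge\eta/2$ for large $k$, and \eqref{bessel} gives $Mc_0^2c\eta/2\le C_1$. This is false for large $M$.
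\end{proof}

From now on we treat two settings in parallel: the equation on $S$, and the beam equations with $\kappa=1$ and arbitrary $b\in\mathcal O$.

\begin{theorem}\label{inversethm}
In either setting, let $u_k$ be linear solutions with $\|u_k(0)\|_2\le C$ and $\|u_k\|_{p,\R}\ge c>0$. Then, along a subsequence, there are $\omega_k\to\omega$ and $f_k\rightharpoonup\phi\ne0$ such that $U_{\omega_k}(\cdot)f_k$ is obtained from $u_k$ as follows:
\begin{itemize}
\item[(i)] on $S$, by a time translation, a left translation and the map $u\mapsto\Gamma_{\omega_k}(t)u(\eps_k^2t)$, where $\eps_k>0$;
\item[(ii)] for the beam equations, by a time translation, a dilation and a Galilean symmetry, so that $\eps_k=0$ and $\kappa_k>0$.
\end{itemize}
\end{theorem}

\begin{proof}
We omit the index $k$ and write $U$ for the propagator. All constants are independent of $k$, and $c>0$ may decrease from line to line.

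\emph{Step 1: a time scale.} Put $\beta(t)=\|u(t)\|_p^{p-1}$, so that $\|\beta\|_{L^{p'}(\R)}\lesssim1$. Put $\mu=\sup_{|I|\le1}|I|^{-1/p}\int_I\beta$, the supremum being over intervals. Pairing $u$ with $F(u)$, we get
\[
c\le\Big\|\int U(0,t)F(u(t))\,dt\Big\|_2^2\le\iint\|U(t,t')\|_{p'\to p}\,\beta(t)\beta(t')\,dt\,dt' .
\]
By \eqref{disp} or \eqref{beamdisp}, the region $|t-t'|>1$ contributes at most a constant times $\sum_j(\int_j^{j+1}\beta)^2\lesssim\mu^{2-p'}$. For the other region we use Hedberg's device \cite{H}. If $\beta^*$ is the maximal function of $\beta$, then for all $r>0$
\[
\int_{|s|\le1}|s|^{-2/p}\beta(t-s)\,ds\lesssim r^{1-2/p}\beta^*(t)+r^{-1/p}\mu .
\]
The best $r$ gives $\mu^{2-p'}\beta^*(t)^{p'-1}$. By the maximal theorem, this region also contributes $\lesssim\mu^{2-p'}$. Hence there is an interval $I$ of length $\ell\le1$ with $\int_I\beta\ge c\,\ell^{1/p}$.

We rescale $I$ to $[0,1]$. For the beam equations we do so by a time translation and a dilation. On $S$, we rescale time, multiply $u$ by $\ell^{n/4}$, and multiply the measure by $\ell^{-n/2}$; a \emph{unit ball} then means a geodesic ball of radius $\sqrt\ell$, while $d$ keeps its meaning. Let $K$ be the kernel of the rescaled propagator. For $\delta\le|t-t'|\le1$ we have $|K|\le C_\delta$, and on $S$, by \eqref{pointwise},
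\begin{equation}\label{decay}
|K(t,x;t',y)|\le C_\delta\,e^{-Qd(x,y)/4}.
\end{equation}

\emph{Step 2: a level set.} We now have $\int_0^1\|u(t)\|_p^{p-1}dt\ge c$. Take $q>p$ close to $p$, and let $2/r=n(\frac12-\frac1q)$, so that $r>\max\{2,q/p'\}$. The dispersive estimate gives the Strichartz bound $\int_0^1\|u(t)\|_q^r\,dt\lesssim1$. For $B>1$,
\[
\|u\mathbf 1_{|u|>B}\|_p^p\le B^{p-q}\|u\|_q^q,\qquad\|u\mathbf 1_{|u|<1/B}\|_p^p\le B^{2-p}\|u\|_2^2 .
\]
So, for a large fixed $B$, the set $E=\{(t,x):0\le t\le1,\ |u|\ge1/B\}$ has measure at least $c$. Its time slices $E_t$ have measure at most $C$, by conservation of mass.

Put $g=\mathbf 1_Eu/|u|$. Pairing $u$ with $g$ as before gives
\[
\iint\langle U(t,t')g(t'),g(t)\rangle\,dt\,dt'\ge c .
\]
The region $|t-t'|<\delta$ contributes $O(\delta)$, and we discard it for a small fixed $\delta$. It follows that the bounded function
\[
G(t',y)=\iint_{|t-t'|\ge\delta}K(t,x;t',y)\,\overline{g(t,x)}\,dx\,dt
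\]
satisfies $\int_E|G|\ge c$. Hence there is a set $\mathcal T\subset[0,1]$ of measure at least $c$ such that, for $t'\in\mathcal T$, the set $Y_{t'}=\{y\in E_{t'}:|G(t',y)|\ge c\}$ has measure at least $c$.

\emph{Step 3: concentration in space.} We claim that, for large $k$ and each $t'\in\mathcal T$, some unit ball $B_{t'}$ satisfies $|Y_{t'}\cap B_{t'}|\ge c$. Otherwise, along a subsequence, there are times $t'=t_k'\in\mathcal T$ such that the supremum of these measures over all unit balls tends to zero.

Consider first the space $S$. By \eqref{decay}, there is $r_0$ such that the points with $d(x,y)>r_0$ contribute at most half of $|G(t',y)|$ for $y\in Y_{t'}$. So $[0,1]\times B(y,r_0)$ meets $E$ in measure at least $c$ for each such $y$. Therefore $Y_{t'}$ is covered by a bounded number of balls of radius $2r_0$. After a left translation, we may restrict $y$ to $B(e,2r_0)$ and $x$ to $B(e,3r_0)$. If $\ell$ does not tend to zero, covering $B(e,2r_0)$ by unit balls gives a contradiction. If $\ell\to0$, Proposition \ref{kernelprop}(ii) gives \eqref{large} in normal coordinates, with
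\[
\lambda=1/\ell,\qquad z=(\sigma,x),\qquad\sigma=t-t',\qquad\varphi=d(x,y)^2/4\sigma .
\]
The map $y\mapsto\nabla_x\varphi=-\exp_x^{-1}(y)/2\sigma$ is a diffeomorphism, and $\partial_\sigma\varphi=-|\nabla_x\varphi|^2$ in the Riemannian norm. Thus $\nabla_z\varphi(z,\cdot)$ parametrizes an elliptic paraboloid, and Lemma \ref{concentration} gives a contradiction.

For the beam equations, choose $\lambda\ge1$ so large that restricting the space variables to $B(0,\lambda^{1/2})$ removes measure $o(1)$ from $E$ and from $Y_{t'}$. Dilate this ball to the unit ball. Since $\mathcal S$ is quadratic, \eqref{mehler} gives \eqref{large} with $\varphi_k=\mathcal S$; the amplitude depends only on time and is absorbed into $g_k$. The parameters of $\mathcal S$ lie in a compact set, so these phases converge along a subsequence. For the limit, $\partial_x\partial_y\mathcal S$ is invertible, and $\partial_t\mathcal S+|\nabla_x\mathcal S|^2$ is independent of $y$ by the Hamilton-Jacobi equation. Lemma \ref{concentration} applies again, and the claim is proved.

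\emph{Step 4: the weak limit.} We take the centres of the balls in a countable dense set, so that they depend measurably on $t'$. For $t\in\mathcal T$ put $\psi_t=U(0,t)\mathbf 1_{B_t}u(t)$. Then $\langle\psi_t,u(0)\rangle\ge c$, and hence $\|\int_{\mathcal T}\psi_t\,dt\|_2^2\ge c$. Expanding the square, we find $t,t'\in\mathcal T$ such that $\sigma=t-t'$ satisfies $|\sigma|\ge c$ and $|\langle\psi_{t'},\psi_t\rangle|\ge c$. Since $B_t$ has bounded measure, there is $x\in B_t$ with
\begin{equation}\label{correlation}
\Big|\int_{B_{t'}}K(t,x;t',y)\,u(t',y)\,dy\Big|\ge c .
\end{equation}
Translate time so that $t'=0$, and let $y_0$ be the centre of $B_{t'}$.

On $S$, translate $y_0$ to $e$. By \eqref{decay}, $d(e,x)$ is bounded. Put $\eps=\sqrt\ell$ and $\kappa=d(e,x)/|\sigma|$, and choose $b$ with $\gamma_b(\kappa\sigma)=x$. For the beam equations, where now $\kappa=\ell$, apply \eqref{galilei} with $Y(0)=-y_0$ and $Y(\sigma)=-x$. In both cases \eqref{correlation} becomes
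\[
\Big|\int_{|y|<1}K_{\omega_k}(\sigma_k,0;0,y)\,f_k(y)\,dy\Big|\ge c .
\]
Along a subsequence, $\omega_k\to\omega$, $\sigma_k\to\sigma\ne0$ and $f_k\rightharpoonup\phi$. Proposition \ref{continuity} shows that $\phi\ne0$.
\end{proof}

\section{The mass-critical equation on Damek-Ricci spaces}

In either setting, let $\mathcal N(M)$ be the supremum of $\|u\|_{p,I}$ over all intervals $I$ and all nonlinear solutions on $I$ of mass at most $M$. Let $\mathcal G$ be the group of left translations on $S$. For the beam equations, let it be the group of operators $f\mapsto e^{i(\vartheta+\xi\cdot x)}f(\cdot-x_0)$. Each element of $\mathcal G$ preserves all $L^q$ norms. Applied at a given time, it extends to a symmetry of the equation.

We shall show that $\mathcal N$ is finite, first for the beam equations and then on $S$. Both proofs begin with the same reduction.

\begin{prop}\label{minimal}
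Suppose that $\mathcal N(M)=\infty$ for some $M$. In the case of $S$, suppose also that $\mathcal N$ is finite for the beam equations. Then there are a global solution $u$ with $\|u\|_{p,\R}=\infty$ and a compact set $\mathcal K\subset L^2\setminus\{0\}$ such that
\begin{equation}\label{compact}
u(t)=g(t)\psi(t),\qquad g(t)\in\mathcal G,\quad\psi(t)\in\mathcal K\qquad\forall t\in\R .
\end{equation}
Moreover $U(0,t)u(t)\rightharpoonup0$ as $|t|\to\infty$.
\end{prop}

\begin{proof}
Put $M_c=\sup\{M:\mathcal N(M)<\infty\}\in(0,\infty)$. Call a sequence of maximal solutions $u_k$, defined near $t=0$, \emph{critical} if their masses have upper limit at most $M_c$, and their $L^p$ norms on both $t>0$ and $t<0$ tend to infinity. Infinite norms are allowed. Critical sequences exist, by time translation. We first show that, for every critical sequence, a subsequence of $u_k(0)$ converges modulo $\mathcal G$.

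By the small data theory, Theorem \ref{inversethm} applies to the linear evolutions of $u_k(0)$. The same changes of variables turn $u_k$ into the solution with data $(\omega_k,t_k,f_k)$, where $t_k$ is the image of the time $0$. We may assume that $t_k\to t_0\in[-\infty,\infty]$. Since
\[
\limsup\|f_k-\phi\|_2^2\le M_c-\|\phi\|_2^2<M_c,
\]
the solutions with data $(\omega_k,t_k,f_k-\phi)$ are global and bounded in $L^p$ for large $k$. By Proposition \ref{split}, the solution with data $(\omega,t_0,\phi)$ has infinite $L^p$ norm.

Dodson's theorem therefore excludes $\kappa=\eps=0$. In the case of $S$, our hypothesis also excludes $\eps=0<\kappa$. So the limiting equation is, up to a change of variables, one of those defining $M_c$. Consequently $\|\phi\|_2^2=M_c$, and $f_k\to\phi$ strongly.

If $t_0=+\infty$, then $\|T_{\omega_k}f_k\|_{p,[t_k,\infty)}\to0$ by Lemma \ref{limits}(i), so $u_k$ is small for $t>0$. This is impossible, and so is $t_0=-\infty$. Hence $U_{\omega_k}(t_k)f_k$ converges in $L^2$. The unitary maps $\Gamma_{\omega_k}(t_k)$, or the dilations, converge strongly to a unitary map. Undoing them, we see that $u_k(0)$ converges modulo $\mathcal G$.

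Let $u$ be the maximal solution with the limiting datum, and with a limiting frame $b$ in the case of the beam equations. By continuous dependence, its $L^p$ norm is infinite in both time directions. Every sequence of time translates of $u$ is thus critical, so its trajectory is precompact modulo $\mathcal G$. Choose representatives $\psi(t)$, each within distance $\|u(0)\|_2/2$ of a fixed finite subset of the trajectory. No sequence of them tends weakly to zero, whereas elements of $\mathcal G$ which leave every compact set tend weakly to zero. It follows that the representatives form a precompact set. This proves \eqref{compact}.

By compactness and Lemma \ref{limits}(i), the linear evolutions of elements of $\mathcal K$ have uniformly small $L^p$ norm on $[-\eta,\eta]$ when $\eta$ is small. Hence $u$ is global, and
\begin{equation}\label{short}
\sup_t\|u\|_{p,[t-\eta,t+\eta]}\to0\qquad\text{as }\eta\to0 .
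\end{equation}
Finally, for each $\delta>0$, all the $u(t)$ lie within $L^2$ distance $\delta$ of a bounded subset of $L^{p'}$. Since $\|U(t,0)\chi\|_p\to0$ for $\chi\in C_c$, the weak convergence follows.
\end{proof}

\begin{theorem}\label{beamthm}
Let $b\in\mathcal O$ and $\kappa>0$. For every $f\in L^2(\R^n)$, the solution of \eqref{beam} with $R=R_b$ and $w(0)=f$ is global, and $\|w\|_{p,\R}\le C(\|f\|_2)$.
\end{theorem}

\begin{proof}
By dilation we may take $\kappa=1$. Suppose that the statement fails, and let $u$ be given by Proposition \ref{minimal}. Write $x=(x',z)$ with $z=x_n$, and $\Theta_\sigma f(x)=f(x',z+\sigma)$. The potential does not depend on $z$, so $\Theta_\sigma$ commutes with the flow. Fix $\eta>0$ such that all solutions with data in $\mathcal K$ and frame in $\mathcal O$ have small $L^p$ norm on $I=[0,\eta]$. By continuous dependence, these solutions form a compact set $\mathcal W\subset L^p(I\times\R^n)$, and their values at time $\eta$ form a compact subset of $L^2\setminus\{0\}$.

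\emph{Step 1: a local estimate.} We claim that for each $\delta>0$ there is $C_\delta$ such that, for all $w\in\mathcal W$ and $\sigma\in\R$,
\begin{equation}\label{ehrling}
\|F(\Theta_\sigma w)-F(w)\|_{p',I}\le\delta\|\Theta_\sigma w(0)-w(0)\|_2+C_\delta|\sigma| .
\end{equation}
Otherwise there are $w_k$ and $\sigma_k$ which violate this with $C_\delta=k$. Let $N_k$ be the left side. It is bounded, so $\sigma_k\to0$, and we may assume that $w_k$ converges in $L^p$. The functions $v_k=(\Theta_{\sigma_k}w_k-w_k)/N_k$ solve linear equations with data of norm at most $1/\delta$ and forcing of $L^{p'}$ norm $1$. They are bounded in $L^p$, and precompact in $L^1_{\rm loc}$ by Lemma \ref{limits}(ii). They tend to zero as distributions, because $|\sigma_k|/N_k\le1/k$. Hence $v_k\to0$ in $L^{p'}_{\rm loc}$.

By \eqref{lip}, the forcing is bounded by $C(|w_k|+|\Theta_{\sigma_k}w_k|)^{p-2}|v_k|$. The coefficient of $|v_k|$ converges in $L^{p/(p-2)}$. Approximating its limit by bounded functions of compact support, we see that the forcing tends to zero in $L^{p'}$. This contradiction proves \eqref{ehrling}.

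\emph{Step 2: regularity in $z$.} Let $\zeta(t)$ be the last component of the frequency $\xi$ of $g(t)$. On $[t,t+\eta]$, the solution $u$ is the image of an element of $\mathcal W$ under a time translation and a symmetry \eqref{galilei} with $\dot Y_n/2=\zeta(t)$. We thus have two representations of $u(t+\eta)$ by elements of compact subsets of $L^2\setminus\{0\}$. Comparing them gives $|\zeta(t+\eta)-\zeta(t)|\le C$. Put
\[
\mu(\sigma)=\sup_t\|\Theta_\sigma\psi(t)-\psi(t)\|_2=\sup_t\|\Theta_\sigma u(t)-e^{i\sigma\zeta(t)}u(t)\|_2<\infty .
\]
Fix $t_0$, and put $I_j=t_0+j\eta+I$. The function $v=\Theta_\sigma u-e^{i\sigma\zeta(t_0)}u$ solves the linear equation with forcing $G=F(\Theta_\sigma u)-e^{i\sigma\zeta(t_0)}F(u)$. By \eqref{ehrling} and the bound on the increments of $\zeta$,
\[
\|G\|_{p',I_j}\le\delta\mu(\sigma)+C_\delta(1+|j|)|\sigma| .
\]
Since $U(t_0,t)v(t)\rightharpoonup0$, Duhamel's formula gives, with weakly convergent integrals,
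\[
v(t_0)=i\int_{t_0}^\infty U(t_0,t)G(t)\,dt=-i\int_{-\infty}^{t_0}U(t_0,t)G(t)\,dt .
\]
We take the inner product of these two expressions. By \eqref{beamdisp} and the Hardy-Littlewood-Sobolev inequality,
\[
\|v(t_0)\|_2^2\le C\sum_{j\ge0>j'}e^{-c(j-j')}\|G\|_{p',I_j}\|G\|_{p',I_{j'}} .
\]
Thus $\mu(\sigma)\le C\delta\mu(\sigma)+C_\delta'|\sigma|$, with $C$ independent of $\delta$. For small $\delta$ we get $\mu(\sigma)\lesssim|\sigma|$. Hence $\sup_t\|\partial_z\psi(t)\|_2<\infty$. By the Strichartz estimates for $v$, we also have $\partial_zu\in L^p$ and $\partial_zF(u)\in L^{p'}$ on bounded time intervals.

\emph{Step 3: an interaction estimate.} We use a Morawetz identity for marginal densities, in the spirit of \cite{PV,ACD}. Define functions of $(t,z)$ by
\[
(\varrho,\,j,\,\mathfrak e,\,\mathfrak p)=\int_{\R^{n-1}}\big(|u|^2,\ 2\Ima(\bar u\,\partial_zu),\ |\partial_zu|^2,\ |u|^p\big)\,dx' .
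\]
In the sense of distributions,
\begin{equation}\label{laws}
\partial_t\varrho+\partial_zj=0,\qquad
\partial_tj+\partial_z\big(4\mathfrak e-\partial_z^2\varrho+(2-\tfrac4p)\mathfrak p\big)=0 .
\end{equation}
To justify this, consider the linear equation with Schwartz data $f$ and Schwartz forcing $G$. Direct computation gives these laws without $\mathfrak p$, and with right sides $2\Ima\int\bar uG\,dx'$ and $2\Rea\int(\bar G\,\partial_zu-\bar u\,\partial_zG)\,dx'$. By the Strichartz estimates and density, they persist when $f,\partial_zf\in L^2$ and $G,\partial_zG\in L^{p'}$. The choice $G=F(u)$ gives \eqref{laws}.

Put
\[
\mathcal M(t)=\iint\tanh(z-\tilde z)\,j(t,z)\,\varrho(t,\tilde z)\,dz\,d\tilde z .
\]
Since $\tanh$ is odd, this expression is invariant under $\mathcal G$. It is therefore bounded, by Step 2. Let a tilde denote evaluation at $\tilde z$. From \eqref{laws},
\[
\mathcal M'(t)=\iint\frac{2\mathfrak e\tilde\varrho+2\tilde{\mathfrak e}\varrho-j\tilde\jmath+\varrho_z\tilde\varrho_z+(2-\frac4p)\,\mathfrak p\tilde\varrho}{\cosh^2(z-\tilde z)}\,dz\,d\tilde z .
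\]
The Cauchy-Schwarz inequality gives $j^2+\varrho_z^2\le4\mathfrak e\varrho$, so the sum of the first four terms is nonnegative. The integral of the last term is a $\mathcal G$-invariant functional of $u(t)$ which is positive and lower semicontinuous on $L^2\setminus\{0\}$. It is thus bounded below on $\mathcal K$ by some $c>0$. Hence $\mathcal M'\ge c$, which contradicts the boundedness of $\mathcal M$.
\end{proof}

We return to $S$. For the solution $u$ with datum $f$, put $\mathcal R_tf=e^{-itL}u(t)-f$. For $0<\delta\le1$ put
\[
\|f\|_{(\delta)}^2=\|f\|_2^2+\langle P_\delta f,f\rangle,\qquad f_\delta=\mathbf 1_{[0,1/\delta]}(-L)f .
\]
The spectral theorem gives
\begin{equation}\label{Kfunctional}
\begin{aligned}
\|f\|_{(\delta)}&\lesssim\min\{\|f\|_{H^1},\ \delta^{-1/2}\|f\|_2\},\\
\|f\|_{(\delta)}&\gtrsim\|f_\delta\|_{H^1}+\delta^{-1/2}\|f-f_\delta\|_2 .
\end{aligned}
\end{equation}
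We shall use these inequalities as in Tartar's nonlinear interpolation \cite{T}, together with the following local estimates.

\begin{lemma}\label{local}
Let $0\in I$, and suppose that $\|e^{itL}f\|_{p,I}$ and $\|e^{itL}\tilde f\|_{p,I}$ are at most $\alpha$, where $\alpha$ is sufficiently small. Then, for $t\in I$,
\[
\|\mathcal R_tf-\mathcal R_t\tilde f\|_2\lesssim\alpha^{p-2}\|f-\tilde f\|_2 .
\]
If $f\in H^1$, then $u\in C(I;H^1)$, and
\[
\|\langle D\rangle u\|_{p,I}\lesssim\|f\|_{H^1},\qquad\|\mathcal R_tf\|_{H^1}\lesssim\alpha^{p-2}\|f\|_{H^1}.
\]
\end{lemma}

\begin{proof}
The Picard iterates have $L^p$ norm at most $2\alpha$. The first bound follows from \eqref{lip} and the Strichartz estimates. By \eqref{riesz} and the chain rule,
\[
\|\langle D\rangle F(u)\|_{p',I}\lesssim\|u\|_{p,I}^{p-2}\|\langle D\rangle u\|_{p,I}.
\]
So the iterates satisfy the second bound uniformly, and it passes to their limit. Duhamel's formula gives the remaining assertions.
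\end{proof}

\begin{theorem}\label{main}
Let $S$ be a Damek-Ricci space or a real hyperbolic space, of dimension $n\ge2$. For every $f\in L^2(S)$, the problem \eqref{NLS} has a unique solution
\[
u\in C(\R;L^2(S))\cap L^{2+4/n}(\R\times S).
\]
There is a finite nondecreasing function $C$, depending only on $S$, such that
\[
\|u\|_{L^{2+4/n}(\R\times S)}\le C\big(\|f\|_{L^2(S)}\big).
\]
\end{theorem}

\begin{proof}
It suffices to show that $\mathcal N$ is finite. Suppose that it is not. By Theorem \ref{beamthm}, Proposition \ref{minimal} applies, and we let $u$ be the solution it provides.

We first show that $u$ is bounded in $H^1$. Let $\alpha$ be a small constant, and choose $\eta$ such that $\|e^{itL}\psi\|_{p,[-\eta,\eta]}\le\alpha/2$ for all $\psi\in\mathcal K$. Translate any given time to $0$, and put $f=u(0)$. For small $\delta$, Lemma \ref{local} applies to both $f$ and $f_\delta$. By \eqref{Kfunctional},
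\begin{equation}\label{small}
\begin{aligned}
\|\mathcal R_{\pm\eta}f\|_{(\delta)}
&\le C\|\mathcal R_{\pm\eta}f_\delta\|_{H^1}+C\delta^{-1/2}\|\mathcal R_{\pm\eta}f-\mathcal R_{\pm\eta}f_\delta\|_2\\
&\le C'\alpha^{p-2}\|f\|_{(\delta)}\le\tfrac14\|f\|_{(\delta)},
\end{aligned}
\end{equation}
where the last inequality fixes $\alpha$.

Since $e^{-itL}u(t)\rightharpoonup0$, we have the weakly convergent formulas
\[
f+\mathcal R_\eta f=i\int_\eta^\infty e^{-itL}F(u(t))\,dt,\qquad
f+\mathcal R_{-\eta}f=-i\int_{-\infty}^{-\eta}e^{-itL}F(u(t))\,dt .
\]
By \eqref{short}, the integral of $\|F(u(t))\|_{p'}$ over any interval of length $\eta$ is uniformly bounded. Corollary \ref{smoothing} therefore gives
\begin{multline*}
|\langle P_\delta(f+\mathcal R_\eta f),\,f+\mathcal R_{-\eta}f\rangle|\\
\le C_\eta\int_\eta^\infty\!\!\int_{-\infty}^{-\eta}\frac{\|F(u(t))\|_{p'}\|F(u(t'))\|_{p'}}{|t-t'|^{5/2}}\,dt'\,dt
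\le C\sum_{j,j'\ge1}(j+j')^{-5/2}<\infty,
\end{multline*}
uniformly in $\delta$. Expanding the left side and using \eqref{small}, we get
\[
\|f\|_{(\delta)}^2\le C+\tfrac9{16}\|f\|_{(\delta)}^2 .
\]
Now let $\delta\to0$. The constants do not depend on the time chosen, so $\sup_t\|u(t)\|_{H^1}<\infty$. By Lemma \ref{local}, $u\in C(\R;H^1)$, and $\nabla u\in L^p$ on bounded time intervals.

We conclude with the Morawetz argument of \cite{IS}, which carries over to $S$ as follows. Let $\Phi$ be a smooth radial solution of $\Delta\Phi=1$, so that $\Phi'(r)=A(r)^{-1}\int_0^rA$. Since $A'/A$ decreases to $Q$, we have $0\le\Phi'\le A/A'\le1/Q$. Thus $\Phi''=1-\Phi'A'/A\ge0$. The distance function is convex, so the Hessian of $\Phi$ is nonnegative. It is bounded, because its trace is $1$.

Put $\mathcal M(v)=2\Ima\int\bar v\,\nabla\Phi\cdot\nabla v$. The smooth function $v=e^{\delta\Delta}u$ solves the linear equation with forcing $G=e^{\delta\Delta}F(u)$. Since $\Delta^2\Phi=0$, integration by parts gives
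\[
\frac d{dt}\mathcal M(v)=4\int\operatorname{Hess}\Phi(\nabla v,\nabla\bar v)+2\Rea\int\bar G\,(2\nabla\Phi\cdot\nabla v+v).
\]
We drop the first term, integrate over $[-T,T]$ and let $\delta\to0$. The limit is justified by \eqref{riesz} and the regularity just proved. We obtain
\[
\big(2-\tfrac4p\big)\,\|u\|_{p,[-T,T]}^p\le\mathcal M(u(T))-\mathcal M(u(-T))\lesssim\sup_t\|u(t)\|_{H^1}^2 .
\]
This contradicts $\|u\|_{p,\R}=\infty$.
\end{proof}

\section{An application: scattering in Sobolev spaces}\label{application}

We finish by deducing the asymptotic behaviour of solutions from Theorem \ref{main}.

\begin{theorem}
Let $0\le s\le1$ and $f\in H^s(S)$. The solution of \eqref{NLS} is bounded and continuous with values in $H^s(S)$, and there are $f_\pm\in H^s(S)$ such that
\[
\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta}f_\pm\|_{H^s(S)}=0 .
\]
The maps $f\mapsto f_\pm$ are homeomorphisms of $L^2(S)$ which preserve the mass.
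\end{theorem}

\begin{proof}
The function $\beta_tf=f+\mathcal R_tf$ is the same whether the equation is written with $\Delta$ or with $L$. Since $F(u)\in L^{p'}(\R\times S)$, the Strichartz estimates show that $\beta_tf$ has limits $f_\pm$ in $L^2$.

Conversely, \eqref{integral} with $\eps=1$ and $t_0=\pm\infty$ has a unique solution near $t_0$ for any datum. By Theorem \ref{main}, this solution is global and has finite $L^p$ norm. So the maps $f\mapsto f_\pm$ are bijections which preserve the mass. They and their inverses are continuous by Lemma \ref{stability}.

Given two data of mass at most $M$, Theorem \ref{main} lets us cut $\R$ into a number of intervals, bounded in terms of $M$, on which Lemma \ref{local} applies to both solutions. Iterating the lemma, we obtain
\[
\|\beta_tf-\beta_t\tilde f\|_2\le C_M\|f-\tilde f\|_2,\qquad
\|\beta_tf\|_{H^1}+\|\langle D\rangle u\|_{p,\R}\le C_M\|f\|_{H^1}.
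\]
For $s=1$ it follows that $\langle D\rangle F(u)\in L^{p'}(\R\times S)$, which gives the result. For $0<s<1$, these bounds and \eqref{Kfunctional} give $\|\beta_tf\|_{(\delta)}\le C_M\|f\|_{(\delta)}$ for all $t$ and $\delta$. By the spectral theorem,
\[
\|f\|_{H^s}^2\asymp\int_0^1\delta^{-s}\,\|f\|_{(\delta)}^2\,d\delta .
\]
Boundedness in $H^s$ follows. Continuity and convergence in $H^s$ follow from the corresponding statements in $L^2$ by dominated convergence.
\end{proof}

\end{document}
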